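\documentclass[prfluids,notitlepage,longbibliography]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\T}{\mathbb T}
\newcommand{\Cp}{\mathbb C^+}
\newcommand{\Cov}{\mathcal C}
\newcommand{\En}{\mathcal E}

\begin{document}

\title{Exact tail of the wave statistics in integrable turbulence of deep water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider unidirectional deep water waves governed by the focusing nonlinear Schr\"odinger equation (NLSE) and generated by a periodic Gaussian signal with a Gaussian-shaped spectrum. For every nonlinearity-to-dispersion ratio and every period, we prove that the law of the wave field converges to a stationary state as the distance grows. In this state, the probability that the envelope exceeds a large value $a$ is $\exp[-\gamma a+o(a)]$, whereas it is Gaussian in $a$ at the wavemaker. The rate $\gamma$ is given exactly by a linear eigenvalue problem that involves only the covariance of the forcing. For strong nonlinearity it tends to the rate of the Bessel law predicted by soliton gas theory, and at finite nonlinearity it is strictly larger. An event of height $a$ requires a number of solitons of order at least $\sqrt a$. The proof uses Darboux transformations as measure-preserving maps of the invariant tori.
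\end{abstract}
\maketitle

\section{Introduction}
Random waves that obey an integrable equation keep the memory of infinitely many invariants. The statistical state that they reach, known as integrable turbulence \cite{Zakharov09}, therefore depends on how they were generated. For the focusing NLSE, an initially Gaussian field develops a heavy tail, which has been measured in wave tanks \cite{Onorato04} and in optical fibers \cite{Walczak15}. In a large basin, Cazaubiel {\em et al.} \cite{Cazaubiel18} observed solitons and extreme events emerging together from a stochastic background. They found a heavy-tailed distribution that stops evolving with distance, and left open the mechanism that establishes this state.

Theory has since progressed in two limits. For strong nonlinearity, simulations show that the intensity, normalized by its mean, has a density close to the Bessel law $2K_0(2\sqrt{\,\cdot\,})$ \cite{Agafontsev21}. Soliton gas theory explains the associated doubling of the kurtosis \cite{Congy24}. In the work closest to ours, Congy and El \cite{CongyEl26} derive the Bessel law itself. Their derivation is restricted to the semiclassical limit. It relies on a soliton gas resolution conjecture and on an ansatz calibrated on the numerically observed statistics of a soliton condensate. For weak nonlinearity, large deviation principles have been proved over limited ranges of the evolution variable \cite{Garrido23,Berforini26,XuLi26}. Between these limits, tails at finite distance are estimated by numerical instanton calculations \cite{Dematteis18}. Proving that a Gaussian law converges to a heavy-tailed one under a nonlinear dispersive equation is listed as an open problem in Ref.~\cite{Grande24}.

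Here, we prove such a convergence for the periodic NLSE at arbitrary nonlinearity, and we determine the exact decay rate of the limiting tail. No assumption is made on the soliton phases.

Section~\ref{sec:nls} collects the known facts that we use. The results are stated in Sec.~\ref{sec:setup}, expressed in basin parameters in Sec.~\ref{sec:est}, and proved in Sec.~\ref{sec:proofs}.

\section{Periodic nonlinear Schr\"odinger equation for deep water waves}\label{sec:nls}
Let $A_{\rm env}$ be the envelope of a carrier $(\omega_0,k_0)$ at distance $x$ from the wavemaker, and let $t$ be the retarded time. With $z=x/g$, where $g$ is the acceleration of gravity, and $\psi=k_0\omega_0A_{\rm env}/\sqrt2$, NLSE reads
\begin{equation}
i\psi_z+\psi_{tt}+2|\psi|^2\psi=0,\qquad \psi|_{z=0}=q,\qquad t\in\T=\mathbb R/\theta\mathbb Z .
\label{NLS}
\end{equation}
The period $\theta$ is that of the forcing. Solutions in the Sobolev space $H^3(\T)$ are global, and the conservation laws keep them bounded in $H^3$.

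To a profile $\psi(t)$ one associates the Zakharov--Shabat system
\begin{equation}
\Phi_t=(-i\lambda\sigma_3+Q)\Phi,\qquad \sigma_3={\rm diag}(1,-1),\qquad Q=\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix}.
\label{ZS}
\end{equation}
Let $T(\lambda)$ be its transfer matrix over $[0,\theta]$, and put
\[
D=\tfrac12{\rm tr}\,T,\qquad X=T-D,\qquad P=\det X=1-D^2 .
\]
The function $D$ is conserved. The zeros $E$ of $P$ are called eigenvalues, and the profile is {\em simple} if all of them are simple. In operator norm, $\|T\|\le e^{\theta|\Ima\lambda|}$. For real $\lambda$, $T\in SU(2)$, so a real eigenvalue has $T=\pm1$ and is multiple. The substitution $\Phi=(1+\sigma_3Q/2i\lambda)\tilde\Phi$ gives
\begin{equation}
T=e^{-i\lambda\theta\sigma_3}+O\big(L|\lambda|^{-1}e^{\theta|\Ima\lambda|}\big)\quad\text{for }|\lambda|\ge L:=1+\|Q\|_\infty^2+\|Q'\|_\infty ,
\label{large}
\end{equation}
even if the two entries of $Q$ are independent. By Rouch\'e's theorem, $P$ has $4N+2$ zeros in $|\lambda|<(N+\frac12)\pi/\theta$ once $N/L$ is large.

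We use three results from the literature.

(F1) {\em Invariant tori} \cite{KT20}. Simple profiles are dense in $H^3$. Each simple profile, and also $q=0$, has a neighborhood in $L^2$, called a chart, with real analytic coordinates $(r_ne^{i\phi_n})_{n\in\mathbb Z}$. For $H^3$ data, the $r_n$ are conserved and $\phi_n(z)=\phi_n(0)-\omega_nz$, with $\omega_n$ real analytic in $q$. For simple $q$, the connected component ${\rm Tor}(q)$ of $q$ in its isospectral set is the product of the circles $r_n={\rm const}>0$. We write $m_q$ for its Haar probability measure and $\langle\cdot\rangle_q$ for the corresponding average.

(F2) {\em Connectedness} \cite{KLT14}. Call $q$ standard if its nonreal eigenvalues are simple and its real eigenvalues are double. Standard profiles form an open, path-connected subset of $H^3$ that contains $0$.

(F3) {\em WKB formula} (Theorems 1.1 and 1.2 of Ref.~\cite{FW17}, where the trace of the transfer matrix is computed). Call $f$ a {\em hump} if it is positive, even, analytic, nonconstant, and nonincreasing on $[0,\theta/2]$. Let $\eta_0\in(0,\max f)$ not be a critical value of $f$. For the profile $Af$ with $A\to\infty$, uniformly for $\zeta$ near $i\eta_0$,
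\begin{equation}
D(A\zeta)=e^{AJ_1(\zeta)}\big[\cos AJ_2(\zeta)+o\big(e^{A|\Ima J_2(\zeta)|}\big)\big].
\label{WKB}
\end{equation}
Here $J_1$ and $J_2$ are the analytic continuations of $J_1(i\eta)=\int_\T(\eta^2-f^2)_+^{1/2}dt$ and $J_2(i\eta)=\int_\T(f^2-\eta^2)_+^{1/2}dt$. Thus $J_2'\ne0$, and either $J_1\equiv0$ or $\Rea J_1>0$.

\section{Statistical set up and main results}\label{sec:setup}
The wavemaker generates the signal
\begin{equation}
q(t)=\sum_{n\in\mathbb Z}\sqrt{\frac{S(\Omega_n)}{\theta}}\,g_ne^{i\Omega_nt},\qquad \Omega_n=\frac{2\pi n}{\theta},\qquad S(\Omega)=\sqrt{2\pi}\,\sigma^2\ell\,e^{-\Omega^2\ell^2/2},
\end{equation}
where the $g_n$ are independent standard complex Gaussians, $\mathbb E|g_n|^2=1$. We denote the law of $q$ by $\mu$. Its covariance is
\[
\Cov(t)=\sigma^2\sum_{j\in\mathbb Z}e^{-(t+j\theta)^2/2\ell^2}.
\]
We also write $\Cov$ for convolution with this kernel on $\T$, and set $\|f\|_\Cov^2=(f,\Cov^{-1}f)_{L^2}$. The parameters $\sigma,\ell,\theta>0$ are arbitrary and fixed.

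\begin{theorem}\label{th1}
Almost every $q$ is {\em generic}, meaning that it is simple and that its frequencies $\omega_n$ are rationally independent. As $z\to\infty$, the law of $\psi(z,\cdot)$ converges weakly on $C^2(\T)$ to the stationary measure $\mu_\infty=\int m_q\,\mu(dq)$.
\end{theorem}

For $s>0$, define the tent $h_s(t)=(s/2-|t|)_+$ on $|t|\le\theta/2$. Let $\Lambda(s)$ be the largest eigenvalue of the linear problem
\begin{equation}
\int_{-\theta/2}^{\theta/2}\Cov(t-t')\,h_s(t')f(t')\,dt'=\Lambda f(t),
\label{eig}
\end{equation}
that is, the norm of $\sqrt{h_s}\,\Cov\sqrt{h_s}$. It is positive and continuous, and $\Lambda(s)/s$ is nondecreasing. There is therefore a unique $\gamma>0$ such that
\begin{equation}
\Lambda(\gamma)=1 .
\label{gamma}
\end{equation}

\begin{theorem}\label{th2}
In the stationary state, at any fixed $t$,
\begin{equation}
\lim_{a\to\infty}\frac1a\ln\mu_\infty\big(|\psi(t)|>a\big)=-\gamma .
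\label{main}
\end{equation}
\end{theorem}

At the wavemaker, the same probability equals $\exp[-a^2/\Cov(0)]$.

\section{Decay rate estimations}\label{sec:est}
The eigenvalue $\Lambda(s)$ is strictly less than the trace $\Cov(0)\int h_s\le\Cov(0)s^2/4$. It is also at most $\|\Cov\|\max h_s=S(0)s/2$. Hence
\begin{equation}
\gamma>2/\sqrt{\Cov(0)},\qquad \gamma\ge 2/S(0).
\end{equation}
The Bessel law \cite{Agafontsev21,CongyEl26} has rate $2/\sqrt{\Cov(0)}$, so it always overestimates the far tail of $\mu_\infty$.

As $\theta\to\infty$, the kernel in Eq.~(\ref{eig}) tends to $\sigma^2e^{-(t-t')^2/2\ell^2}$, and $\gamma\sigma$ tends to a function of $\sigma\ell$ alone. In the notation of Ref.~\cite{Cazaubiel18}, $\sigma=\omega_0\epsilon_\eta$ and $\ell=4\sqrt{\ln2}/\Delta\omega$, where $\epsilon_\eta$ is the steepness and $\Delta\omega$ the bandwidth. Thus $\sigma\ell=4\sqrt{\ln2}\,\tau$, where $\tau=\epsilon_\eta\omega_0/\Delta\omega$ is the nonlinearity-to-dispersion ratio.

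For $s\ll\ell$, perturbation of the constant kernel gives $\Lambda=\frac14\sigma^2s^2[1-s^2/24\ell^2+O(s^4/\ell^4)]$, since the normalized tent has variance $s^2/24$. For $s\gg\ell$, a trial function of width $\sqrt{s\ell}$ gives $\Lambda\sim S(0)s/2$. For long periods we therefore have
\begin{equation}
\gamma\sigma=2+\frac{1}{96\ln2\;\tau^2}+O(\tau^{-4})\quad(\tau\to\infty),\qquad
\gamma\sigma\sim\frac{1}{\sqrt{8\pi\ln2}\;\tau}\quad(\tau\to0).
\end{equation}
The first expansion gives $\gamma\sigma\approx2.05$ at $\tau=0.55$, the value used for the distributions measured in Ref.~\cite{Cazaubiel18}. The semiclassical rate is thus already accurate at moderate $\tau$. At small $\tau$ the tail is much steeper, but it remains exponential.

\section{Proof of the results}\label{sec:proofs}
By translation invariance we take $t=0$ in Eq.~(\ref{main}). The letters $c,C$ denote positive constants. We use standard facts on subharmonic functions \cite{Potential} and Gaussian measures \cite{Bogachev}.

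\subsection{Stationary state}
We prove Theorem~\ref{th1}. The idea of carrying the nondegeneracy of frequencies from small to large data by analyticity comes from KAM theory \cite{KP03}. Here it must pass through several charts.

A nonconstant real analytic function $F$ on a ball of $H^3$ has an absolutely continuous law under $\mu$. Indeed, at each point some derivative of $F$, of order at least one in the real Fourier coordinates, is nonzero. The critical set of $F$ is thus covered by countably many sets $\{\partial^\alpha F=0,\ \partial_j\partial^\alpha F\neq0\}$, which are null by Fubini's theorem. On each set $\{\partial_jF\ne0\}$, Fubini's theorem gives absolute continuity.

Apply this to the discriminant of the $4N+2$ eigenvalues counted after Eq.~(\ref{large}). It is analytic, and not identically zero by (F1). Almost every $q$ is therefore simple.

Let $k$ range over nonzero, finitely supported integer vectors. For simple $q$, the set $\mathcal F(q)=\{k\cdot\omega(q)\}$ does not depend on the chart. It is the set of mean winding rates, along the flow, of the noncontractible continuous maps from ${\rm Tor}(q)$ to a circle. Call a ball contained in a chart {\em good} if, for every real $b$, the set $\{q:b\in\mathcal F(q)\}$ is null in it. By the first paragraph, a ball is good exactly when no $k\cdot\omega$ is constant on it. By analyticity, a ball that overlaps a good ball is good.

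Near $0$, the Birkhoff normal form \cite{KLTZ09,KuksinPoschel96} gives $\omega_n=\Omega_n^2+2|q_n|^2-4\sum_j|q_j|^2$ up to higher order terms, where $q_n$ are the Fourier coefficients. If $k\cdot\omega$ were constant, we would have $2k_j=4\sum_nk_n$ for all $j$, so $k=0$. Small balls around $0$ are thus good.

It remains to connect every simple profile to $0$ within the union $\mathcal O$ of the charts, which is open and dense. By (F2), it suffices to show that $\mathcal O\cap\mathcal V$ is connected for each ball $\mathcal V$ of standard profiles.

The map $(q,\lambda)\mapsto T$ from $H^3\times\mathbb R$ to $SU(2)$ is a submersion. To see this, take an element of $su(2)$ orthogonal to all variations $T^{-1}\delta T$, and conjugate it by the fundamental solution of Eq.~(\ref{ZS}). Variations of $q$ force the result to be diagonal for all $t$, hence a constant multiple of $i\sigma_3$. Variation of $\lambda$ forces this constant to vanish.

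Now join two points of $\mathcal O\cap\mathcal V$ by a segment. The segment and $\lambda$ supply two parameters, whereas $SU(2)$ has dimension three. By the Sard--Smale theorem \cite{Smale65}, some arbitrarily small translate of the segment has $T\neq\pm1$ for all real $\lambda$. Its points are standard and have no real eigenvalue, so they are simple and lie in $\mathcal O$. This proves connectedness.

Consequently, in each chart, every $k\cdot\omega$ has an absolutely continuous law, and almost every $q$ is generic. For any bounded $F$ supported in a chart, the Riemann--Lebesgue lemma gives
\[
\mathbb E\big[F(q)e^{ik\cdot\phi(z)}\big]=\mathbb E\big[F(q)e^{ik\cdot\phi(0)}e^{-izk\cdot\omega}\big]\to0 .
\]
The angles thus become uniform and independent of the $r_n$. Partitioning the simple profiles among countably many charts gives convergence in law in $L^2$. The $H^3$ bounds upgrade it to $C^2$. This proves Theorem~\ref{th1}.

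For generic $q$, the orbit is dense in ${\rm Tor}(q)$, which is therefore bounded in $H^3$. Moreover, $m_q$ is the only flow-invariant probability on ${\rm Tor}(q)$. {\em Every continuous map of ${\rm Tor}(q)$ to itself that commutes with the flow therefore preserves $m_q$.} An example is multiplication by a constant phase.

\subsection{Solitons}
We now describe the eigenvalues of large data $q=Af_A$, where $A\to\infty$ and $f_A\to f$ in $C^2$. We use the variable $\zeta=\lambda/A$ in the upper half-plane $\Cp$, and write $\eta=\Ima\zeta$ and $\nu(F)=\int Fd\nu$. Define
\[
G(\zeta,\zeta')=\ln\Big|\frac{\zeta-\bar\zeta'}{\zeta-\zeta'}\Big|,\qquad G\nu=\int G(\cdot,\zeta')\,\nu(d\zeta'),\qquad \En(\nu)=\nu(G\nu).
\]
This is the interaction kernel of soliton gas theory \cite{ElTovbis20}. The Weyl measure $\nu_r$ has density $\eta/(\pi\sqrt{r^2-\eta^2})$ on the segment $(0,ir)$. It satisfies
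\[
G\nu_r=\eta-\Ima\sqrt{\zeta^2+r^2},\qquad \nu_r(\eta)=r^2/4,
\]
where the root has nonnegative imaginary part. Thus $G\nu_r\le\eta$, with equality on $(0,ir)$. For $I\subset\T$, put $\nu_I=\int_I\nu_{|f(t)|}\,dt$. Then
\begin{equation}
2\nu_I(\eta)=\frac12\int_I|f|^2dt,\qquad \En(\nu_I)=\frac14\iint_{I\times I}\min\big(|f(t)|^2,|f(t')|^2\big)\,dt\,dt' .
\end{equation}

Let $I$ be a set of length $\min(s,\theta)$ on which $|f|$ is largest, and let $f^*$ be the symmetric decreasing rearrangement of $|f|$. Then $\En(\nu_I)=\int_{|t|<|I|/2}|t|f^{*2}dt$, so
\begin{equation}
\Gamma_s(f):=\int_\T h_sf^{*2}dt=2s\,\nu_I(\eta)-\En(\nu_I).
\label{Gamma}
\end{equation}
Moreover $G\nu_I\le s\eta$, with equality on the support of $\nu_\T-\nu_I$.

Finally, set
\[
n_A=\frac1{2A}\sum_{E\in\Cp}\delta_{E/A},\qquad u_A=\frac{1}{2A}\ln|P(A\zeta)|,\qquad u=\theta\eta-G\nu_\T .
\]

\begin{lemma}\label{weyl}
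$u_A\to u$ in $L^1_{\rm loc}(\Cp)$, and $n_A(F)\to\nu_\T(F)$ for every continuous $F$ with $|F|\le C\eta$.
\end{lemma}
\begin{proof}
We first localize the eigenvalues, by a variant of the estimates of Ref.~\cite{BOT22}. For an eigenfunction, $N_\pm=|\Phi_1|^2\pm|\Phi_2|^2$ and $Y=\Phi_1\bar\Phi_2$ are periodic, and
\[
N_-'=2\Ima E\,N_++4\Rea(\bar qY),\qquad Y'=-2i\Rea E\,Y-qN_- .
\]
The first identity gives $\Ima E\int N_+=-2\Rea\int\bar qY$. Using the second twice and integrating by parts gives $2(\Rea E)^2\Ima E\int N_+=\Rea\int(\bar q''Y-\bar q'qN_-)$. Hence, on the support of $n_A$,
\begin{equation}
\eta\le\|f_A\|_\infty,\qquad (\Rea\zeta)^2\eta\le C/A .
\label{cross}
\end{equation}

Next, $w=\Phi_2/\Phi_1$ obeys $w'=2i\lambda w-\bar q-qw^2$. If $\Ima\lambda>2\|q\|_\infty$, the unit disc is invariant. It contains a periodic solution $w$ and a single root $w_0(t)$ of the right-hand side. From $|w-w_0|'\le-\Ima\lambda\,|w-w_0|+|w_0'|$ we get
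\begin{equation}
|w-w_0|\le2\|q'\|_\infty/(\Ima\lambda)^2 .
\label{riccati}
\end{equation}
We have $\Phi_1'/\Phi_1=-i\lambda+qw$ and $-i\lambda+qw_0=-i\sqrt{\lambda^2+|q|^2}$. This determines the eigenvalues of $T$ and shows that $u_A\to u$ for $\eta>2\|f\|_\infty$.

The $u_A$ are subharmonic and at most $\theta\eta+o(1)$, so they are precompact in $L^1_{\rm loc}$. By Eq.~(\ref{cross}), any limit is harmonic off the segment $[0,i\|f\|_\infty]$, and so equals $u$. Taking Laplacians gives $n_A\to\nu_\T$ against compactly supported functions.

By Jensen's formula, $n_A(|\zeta|\le R)\le CR$ for $R\ge1$. With Eq.~(\ref{cross}), this gives
\begin{equation}
n_A(\eta\,1_{\eta<\varepsilon})\le C\varepsilon+C/A ,
\label{tight}
\end{equation}
which extends the convergence to all the stated $F$.
\end{proof}

From now on $q$ is generic. For $\psi\in{\rm Tor}(q)$, let $w_\pm(\zeta)$ be the two eigendirections of $T(A\zeta)$, regarded as points $\Phi_2/\Phi_1$ of the Riemann sphere. Let $\alpha\in[0,\pi/2]$ be the angle between these lines of $\mathbb C^2$. Since $X$ is traceless,
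\begin{equation}
V_\psi(\zeta):=\ln\frac{\|X(A\zeta)\|}{|P(A\zeta)|^{1/2}}=\ln\cot\frac\alpha2\ge0 .
\end{equation}
The next lemma shows that a high wave forces $V_\psi$ to be large.

\begin{lemma}\label{trace}
Let $\nu\ge0$ have bounded density and compact support in $\Cp$, with $G\nu\le s\eta$. For every $\psi\in{\rm Tor}(q)$,
\begin{equation}
s|\psi(0)|\le 2A\,\nu(V_\psi)+2A^2\,n_A(s\eta-G\nu).
\label{traceineq}
\end{equation}
\end{lemma}
\begin{proof}
The function $W=Gn_A-V_\psi/A$ is superharmonic, because $Gn_A+u_A$ is harmonic and $\ln\|X\|$ is subharmonic. On the real axis $V_\psi=0$. By Eq.~(\ref{large}), $V_\psi\to0$ on the semicircles $|\lambda|=(N+\frac12)\pi/\theta$. Thus $W\ge0$ by the minimum principle.

Apply Eq.~(\ref{riccati}) to $\psi$, together with its analogue for $\Phi_1/\Phi_2$. At $\lambda=iy$, the eigenvectors of $T$ are $(1,-\bar\psi(0)/2y)$ and $(-\psi(0)/2y,1)$, up to $O(y^{-2})$. Therefore $\cos\alpha=|\psi(0)|/y+O(y^{-2})$, and
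\begin{equation}
\lim_{y\to\infty}yW(iy)=2n_A(\eta)-|\psi(0)|/A^2 .
\label{Winf}
\end{equation}
Being nonnegative and superharmonic, $W$ is an increasing limit of potentials $G\rho$ of compactly supported measures. For each of them,
\[
2\nu(G\rho)=2\rho(G\nu)\le2s\rho(\eta)=s\lim_{y\to\infty} yG\rho(iy)\le s\lim_{y\to\infty} yW(iy).
\]
Passing to the limit gives Eq.~(\ref{traceineq}).
\end{proof}

Since $W\geq0$, Eq.~(\ref{Winf}) contains the bound $|\psi(0)|\le\sum_{E\in\Cp}\Ima E$, known for finite-gap solutions \cite{BertolaTovbis17}.

\subsection{Extreme events: upper bound}
Take $\lambda_0=A\zeta_0\in\Cp$ with $P(\lambda_0)\ne0$, and choose one of the two eigenvalues of $T(\lambda_0)$. Let $\Phi(t)$ be the corresponding Bloch solution, $w$ its direction at $t=0$, and $\Pi(t)$ the orthogonal projector on $\Phi(t)$. The classical Darboux transformation \cite{MatveevSalle} is
\begin{equation}
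\tilde\psi=\psi+4\Ima\lambda_0\,\Pi_{12},\qquad \tilde T=BTB^{-1},\qquad B(\lambda)=1-\Pi(0)+\frac{\lambda-\lambda_0}{\lambda-\bar\lambda_0}\Pi(0).
\label{darboux}
\end{equation}
It preserves periodicity and $D$, and it commutes with the flow. We write $w^\#=|\partial_\zeta w|/(1+|w|^2)$ for the spherical derivative.

\begin{lemma}\label{dar}
The map $\psi\mapsto\tilde\psi$ preserves $m_q$. Moreover,
\begin{equation}
V_{\tilde\psi}(\zeta)\le V_\psi(\zeta)+G(\zeta,\zeta_0),\qquad e^{2V_{\tilde\psi}(\zeta_0)}\le4+16(\Ima\zeta_0)^2\,w^\#(\zeta_0)^2 .
\label{darV}
\end{equation}
\end{lemma}
\begin{proof}
Move $\lambda_0$ to the real axis, avoiding the eigenvalues. Then $\tilde\psi$ moves continuously to $\psi$ in the isospectral set, so $\tilde\psi\in{\rm Tor}(q)$. The map is continuous and commutes with the flow, so it preserves $m_q$.

The first inequality holds because $\|B\|\|B^{-1}\|=e^{G(\zeta,\zeta_0)}$. For the second, let $e(\lambda)$ be a holomorphic eigenvector of $T$ with direction $w$. One eigenvector of $\tilde T(\lambda_0)$ spans the range of $B(\lambda_0)$, and is orthogonal to $e(\lambda_0)$. The other is
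\[
\lim_{\lambda\to\lambda_0}\frac{Be}{\lambda-\lambda_0}=\frac{e}{2i\Ima\lambda_0}+(1-\Pi(0))\,\partial_\lambda e .
\]
Hence $\cot\tilde\alpha=2\Ima\zeta_0\,w^\#$. It remains to use $\cot^2(\tilde\alpha/2)\le4+4\cot^2\tilde\alpha$.
\end{proof}

We control $w^\#$ with a local form of the first main theorem of value distribution theory \cite{Nevanlinna}.

\begin{lemma}\label{cover}
Let $\mathcal B$ be a cap of the Riemann sphere, of relative area $\delta\in(0,1]$, and let $\chi\in C_c^\infty(\Cp)$. Then
\begin{equation}
\frac1{\pi\delta}\sum_\pm\int\chi\,1_{\mathcal B}(w_\pm)(w_\pm^\#)^2d^2\zeta=\frac1{2\pi}\int\ln\|X(A\zeta)\|\,\Delta\chi\,d^2\zeta+O_\chi\big(1+\ln\delta^{-1}\big).
\end{equation}
\end{lemma}
\begin{proof}
The matrix $X$ never vanishes, since $P$ has simple zeros. For a unit vector $e$, the holomorphic function $F_e=\det(e,Xe)$ vanishes exactly where $e$ is an eigenvector. Factorizing this quadratic form in $e$ gives
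\[
|F_e|=\frac{2|P|^{1/2}}{\sin\alpha}\prod_\pm\sin\angle(e,w_\pm).
\]
The prefactor lies between $\|X\|$ and $2\|X\|$. On the sphere, $\sin^2\angle(e,w)$ is uniformly distributed in $[0,1]$. The mean of $\ln|F_e|$ over $e\in\mathcal B$ is therefore $\ln\|X\|+O(1+\ln\delta^{-1})$. Now average the identity $\sum_{F_e(\zeta)=0}\chi(\zeta)=(2\pi)^{-1}\int\ln|F_e|\,\Delta\chi$ over $\mathcal B$, and apply the area formula.
\end{proof}

These two lemmas give the central estimate. Let $p$ be a probability measure with bounded density and compact support in $\Cp$. Then, for large $A$ and every $N\ge1$,
\begin{equation}
M_N:=\int\Big\langle\exp\Big[2\sum_{k=1}^NV_\psi(\zeta_k)-\sum_{k\ne l}G(\zeta_k,\zeta_l)\Big]\Big\rangle_q\,\prod_{k=1}^Np(d\zeta_k)\le(C_pA)^N .
\label{coulomb}
\end{equation}
To prove it, replace $\psi$ inside the average by its Darboux transform at $\zeta_N$. By the first inequality in Eq.~(\ref{darV}), the increase of $2V(\zeta_k)$ for $k<N$ is at most $2G(\zeta_k,\zeta_N)$, and is canceled by the interaction terms containing $\zeta_N$. By the second inequality, the integral over $\zeta_N$ is then at most $C+C\sum_\pm p\big((w^\#_\pm)^2\big)$. This is $O(A)$ uniformly in $\psi$, by Lemma~\ref{weyl}, Lemma~\ref{cover} with $\delta=1$, and the bounds
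\begin{equation}
Au_A\le\ln\|X\|\le A\theta\eta+\ln2 .
\label{Xbounds}
\end{equation}
Thus $M_N\le C_pAM_{N-1}$, which proves Eq.~(\ref{coulomb}).

\begin{proposition}\label{upper}
For every $s>0$, $\ln\langle e^{s|\psi(0)|}\rangle_q\le A^2\Gamma_s(f)+o(A^2)$.
\end{proposition}
\begin{proof}
Let $\nu\neq0$ be as in Lemma~\ref{trace}, and take $p=\nu/\nu(1)$ and $N=\lceil A\nu(1)\rceil$. Apply Jensen's inequality to the integral over the $\zeta_k$ in Eq.~(\ref{coulomb}). Since $V_\psi\ge0$,
\[
\langle e^{2A\nu(V_\psi)}\rangle_q\le\exp\big[A^2\En(\nu)+O(A\ln A)\big].
\]
This is trivially true for $\nu=0$ as well. By Lemmas~\ref{weyl} and \ref{trace},
\[
\limsup A^{-2}\ln\langle e^{s|\psi(0)|}\rangle_q\le\En(\nu)+2\nu_\T(s\eta-G\nu).
\]
Take $I$ as in Eq.~(\ref{Gamma}). Let $\nu$ be the restriction of $\nu_I$ to $\eta>2\varepsilon$, averaged over discs of radius $\varepsilon$. By superharmonicity, $\En(\nu)\le\En(\nu_I)$ and $G\nu\uparrow G\nu_I$ as $\varepsilon\downarrow0$. The bound becomes $\En(\nu_I)+2\nu_I(s\eta-G\nu_I)=\Gamma_s(f)$.
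\end{proof}

\subsection{Extreme events: lower bound}
In this subsection $f$ is a hump with $\|f\|_\Cov<\infty$. We first select data whose tori are not too close to degenerate.

\begin{lemma}\label{data}
For large $A$, there is a set $\mathcal Q_A$ of generic data, within $e^{-A^{5/4}}$ of $Af$ in $H^3$, such that
\[
\mu(\mathcal Q_A)\ge\exp\big[-A^2\|f\|_\Cov^2-o(A^2)\big].
\]
Moreover, for every sufficiently small neighborhood $R$ of a point $i\eta_0$ as in (F3), uniformly on $\mathcal Q_A$,
\begin{equation}
Z_R:=\int_R\frac{e^{2Au(\zeta)}}{|P(A\zeta)|}\,d^2\zeta\le A^C .
\label{Z}
\end{equation}
\end{lemma}
\begin{proof}
We have $\mu(\|q\|_{H^3}\le e^{-b})\ge e^{-Cb^{3/2}}$ for large $b$, because only $O(\sqrt b)$ Fourier modes need to be constrained. Take $b=A^{5/4}$. By the Cameron--Martin formula and symmetry, the ball of radius $e^{-b}$ around $Af$ has measure at least $\exp[-A^2\|f\|_\Cov^2-CA^{15/8}]$.

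Next we remove data with very close eigenvalues. Let $N=\lceil A^3\rceil$ and condition on the modes $|n|>N$, whose $H^3$ norm is at most $2e^{-b}$ on this ball. Consider the discriminant $\mathcal D=\prod_{i<j}(E_i-E_j)^2$ of the first $4N+2$ eigenvalues, as a function of the remaining real coordinates. By Eq.~(\ref{large}), it extends holomorphically to any complex ball of radius $CA$, and $|\mathcal D|\le e^{A^7}$ there.

At the point where $q_n=e^{-A}$ for all $|n|\le N$, first-order perturbation of the zero potential gives the eigenvalues $n\pi/\theta\pm ie^{-A}+o(e^{-A})$. At this point, then, $|\mathcal D|\ge e^{-A^7}$. By Cartan's minimum modulus estimate \cite{Levin}, on each real ray of length $CA$ from this point, the set $\{|\mathcal D|<e^{-A^{20}}\}$ has length at most $e^{-A^{12}}$. The dimension is $O(A^3)$ and the Gaussian density is at most $e^{CA^9}$. Integrating in polar coordinates, this set has probability at most $e^{-A^{11}}$. We remove it from the ball, with the nongeneric data, to obtain $\mathcal Q_A$. On $\mathcal Q_A$ the first $4N+2$ eigenvalues are at least $e^{-A^{20}}$ apart.

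Replacing $Af$ by $q\in\mathcal Q_A$ changes $D(A\zeta)$ by at most $e^{CA-b}$ on $R$. So Eq.~(\ref{WKB}) still holds, and Lemma~\ref{weyl} gives $u=\Rea J_1+|\Ima J_2|$. In the conformal variable $y=AJ_2(\zeta)$, the function $H=-e^{-2AJ_1}P$ equals $\cos^2y$ or $-\sin^2y$, up to $o(e^{2|\Ima y|})$. The integrand in Eq.~(\ref{Z}) is $e^{2|\Ima y|}/|H|$. It is bounded outside $O(A)$ unit discs of the $y$-plane. In each of them, $H$ has two zeros $y_1,y_2$ and $|H|\ge c|y-y_1||y-y_2|$. Such a disc contributes at most $C(1+|\ln|y_1-y_2||)\le CA^{20}$.
\end{proof}

\begin{proposition}\label{lower}
Let $I\subset\T$ be an interval centered at $0$, and let $\varepsilon>0$. For large $A$ and all $q\in\mathcal Q_A$,
\[
m_q\big(|\psi(0)|>A^2[2\nu_I(\eta)-\varepsilon]\big)\ge\exp\big(-A^2[\En(\nu_I)+\varepsilon]\big).
\]
\end{proposition}
\begin{proof}
We apply random Darboux transformations and estimate the probability that each of them raises $\Rea\psi(0)$ by almost the full soliton amplitude $2\Ima\lambda_0$. It suffices to treat an arbitrary sequence $q\in\mathcal Q_A$, and to prove the bound with $C\varepsilon$ in place of $\varepsilon$, where $C$ depends only on $f$ and $\theta$.

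{\em Step 1: cells.} Choose a compact $K\subset\Cp$ whose interior carries all but $\varepsilon$ of $\nu_I$. Let $G_M=\min(G,M)$. Since $G\nu_\T$ is continuous, Dini's theorem gives an $M$ with $(G-G_M)\nu_\T\le\varepsilon$ on $K$.

Choose finitely many open rectangles $R_j$, with disjoint closures in the interior of $K$, centered at points $c_j\in(0,i\max f)$, and carrying all but $2\varepsilon$ of $\nu_I$. Take them so small that their diameters are at most $\varepsilon$, that $G_M$ oscillates by at most $\varepsilon$ on each $\bar R_i\times\bar R_j$, and that Eq.~(\ref{Z}) holds on each. This is possible because $f$ has finitely many critical values and $\nu_I$ has no atoms.

{\em Step 2: random transformations.} Draw $\psi_0$ from $m_q$. For each $j$, perform $\lfloor(1-\varepsilon)A\nu_I(R_j)\rfloor$ Darboux transformations with parameter in $R_j$, in any fixed order. Let $j(k)$ be the cell of step $k$. The parameters $\zeta_k$ are independent, with density $e^{2Au}/(Z_{R_j}|P|)$ on their cell, and the eigenvalue of $T$ is chosen by a fair coin. These choices depend only on $D$. By Lemma~\ref{dar}, every iterate $\psi_k$ has law $m_q$.

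Let $\mathcal B$ be the cap of relative area $1/A$ around the direction $(1,1)$. Step $k$ {\em succeeds} if the chosen direction $w(\zeta_k)$ of $\psi_{k-1}$ lies in $\mathcal B$. By Eq.~(\ref{darboux}), $\Rea\psi(0)$ then increases by at least $2A(1-2/A)\Ima\zeta_k$.

Equation~(\ref{coulomb}) with $N=1$ gives $\langle p(V_\psi)\rangle_q=O(\ln A)$ for each $p$. By this and phase invariance, there are sets $\mathcal S_A$ with $m_q(\mathcal S_A)\ge1/3$ on which $\Rea\psi_0(0)\ge0$ and $V_{\psi_0}/A\to0$ in $L^1_{\rm loc}$, uniformly. We claim that for large $A$, whenever $\psi_0\in\mathcal S_A$ and all steps before $k$ have succeeded, step $k$ succeeds with conditional probability at least
\begin{equation}
\exp\Big[-2\sum_{l<k}G_M(c_{j(k)},c_{j(l)})-C\varepsilon A\Big].
\label{step}
\end{equation}

{\em Step 3: the state before step $k$.} If the claim fails, take a sequence of histories that violate it, with $A\to\infty$. Let $X$, $V$ and $w_\pm$ refer to $\psi_{k-1}$. Along a subsequence, $j(k)=j$ is fixed and $A^{-1}\sum_{l<k}\delta_{\zeta_l}$ converges weakly to a measure $\rho$. By Eq.~(\ref{Xbounds}), we may also assume that $A^{-1}\ln\|X\|$ converges in $L^1_{\rm loc}$ to a subharmonic function $u+v$. Then $V/A\to v$, and Eq.~(\ref{darV}) gives $v\le G\rho$. We show that equality holds.

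Fix $r>\max f$. The measure $\nu^*$ with density $\eta/(\pi r|\zeta|)$ on the half-annulus $r<|\zeta|<2r$ has potential $\eta\,r^{-1}\int_r^{2r}\min(1,y^2/|\zeta|^2)\,dy$. This is at most $\eta$, with equality on the support of $\nu_\T$. Let $\nu$ be the restriction of $\nu^*$ to $\eta>\delta$, and apply Lemma~\ref{trace} with $s=1$. The earlier successes give $\liminf|\psi_{k-1}(0)|/A^2\ge2\rho(\eta)\ge2\nu(G\rho)$. Therefore
\[
\nu(G\rho-v)\le\nu_\T(\eta-G\nu),
\]
and the right-hand side tends to $0$ with $\delta$. So $G\rho-v$ vanishes almost everywhere on the half-annulus. It is nonnegative and superharmonic on the connected domain $\Cp\setminus[0,i\max f]$, so it vanishes there. Thus $v=G\rho$ almost everywhere, and
\begin{equation}
(2\pi)^{-1}\Delta(u+v)=\nu_\T-\rho\ge0 .
\label{remaining}
\end{equation}

{\em Step 4: probability of success.} Since $\rho(\bar R_j)\le(1-\varepsilon)\nu_I(R_j)$, there is $\chi\in C_c^\infty(R_j)$ with $0\le\chi\le1$ and $(\nu_\T-\rho)(\chi)>0$. Apply Lemma~\ref{cover} with $\delta=1/A$. By Eq.~(\ref{remaining}), its right-hand side is of order $A$. In particular, for large $A$,
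\begin{equation}
\sum_\pm\int_{R_j}1_{\mathcal B}(w_\pm)(w_\pm^\#)^2\,d^2\zeta\ge1/A .
\label{hit}
\end{equation}

Differentiating the eigenvalue equation of $X$ and projecting orthogonally to the eigenvector gives $w_\pm^\#\le\|\partial_\zeta X\|/(2|P|^{1/2})$. Since $\rho\le\nu_\T$, we have $u+v\le u+G_M\rho+\varepsilon$ in the interior of $K$, and the right-hand side is continuous. Hartogs' lemma, followed by Cauchy's estimate on discs of radius $1/A$, gives $\|\partial_\zeta X\|\le\exp[A(u+G_M\rho+3\varepsilon)]$ on $R_j$. Thus
\[
(w_\pm^\#)^2\le\frac{e^{2Au}}{|P|}\exp\Big[2A\max_{\bar R_j}G_M\rho+6\varepsilon A\Big].
\]
By Eqs.~(\ref{Z}) and (\ref{hit}), step $k$ succeeds with probability at least $\exp[-2A\max_{\bar R_j}G_M\rho-7\varepsilon A]$. By the choice of cells this implies Eq.~(\ref{step}), a contradiction.

{\em Step 5: conclusion.} Multiply the bounds (\ref{step}), and use
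\[
\sum_{k\neq l}G_M(c_{j(k)},c_{j(l)})\le A^2\sum_{i,j}\nu_I(R_i)\nu_I(R_j)G_M(c_i,c_j)\le A^2[\En(\nu_I)+C\varepsilon].
\]
With probability at least $\frac13\exp(-A^2[\En(\nu_I)+C\varepsilon])$, we have $\psi_0\in\mathcal S_A$ and all steps succeed. The last iterate then satisfies $\Rea\psi(0)>A^2[2\nu_I(\eta)-C\varepsilon]$. Its law is $m_q$.
\end{proof}

\subsection{Wave field statistics}
We now average over the forcing to prove Theorem~\ref{th2}.

{\em Upper bound.} The quantity $\Gamma_s(f)$ is the supremum of $\int h|f|^2$ over the rearrangements $h$ of $h_s$. In particular, $\sqrt{\Gamma_s}$ is a continuous seminorm on $L^2$. The kernel $\Cov$ is a heat kernel on the circle, so it is positive and symmetric decreasing.

For $\varphi\in L^2$, write $\sqrt h\,|\varphi|$ as an integral of indicators of intersections of a level set of $\sqrt h$ with one of $|\varphi|$. The rearrangement of an intersection is contained in the intersection of the rearrangements. The Riesz inequality on the circle \cite{BaernsteinTaylor76} therefore gives
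\[
(\sqrt h\,\varphi,\Cov\sqrt h\,\varphi)\le(\sqrt{h_s}\,\varphi^*,\Cov\sqrt{h_s}\,\varphi^*)\le\Lambda(s)\|\varphi\|_{L^2}^2 .
\]
Hence $\Gamma_s(f)\le\Lambda(s)\|f\|_\Cov^2$. By the tail estimate for Gaussian seminorms \cite{Bogachev}, $\mathbb E\,e^{b\Gamma_s(q)}<\infty$ whenever $b\Lambda(s)<1$.

The unit ball of $H^3$ is precompact in $C^2$. Proposition~\ref{upper}, with $A=\|q\|_{H^3}$, therefore shows that for each $\varepsilon>0$ and all generic $q$,
\[
\ln\langle e^{s|\psi(0)|}\rangle_q\le\Gamma_s(q)+\varepsilon\|q\|_{H^3}^2+C_\varepsilon .
\]
Data of bounded norm are covered by the conservation laws. If $s<\gamma$, then $\Lambda(s)<1$. For small $\varepsilon$, H\"older's inequality and Fernique's theorem give $\int e^{s|\psi(0)|}d\mu_\infty<\infty$. By Markov's inequality, the upper limit in Eq.~(\ref{main}) is at most $-\gamma$.

{\em Lower bound.} Let $f$ be the positive eigenfunction of Eq.~(\ref{eig}) at $s=\gamma$, so that $f=\Cov(h_\gamma f)$. It is the limit of the power iteration started from a constant. Each iteration preserves symmetric decreasing functions, so $f$ is symmetric decreasing. It is analytic. It is nonconstant because $\Cov$ is injective and $h_\gamma$ is nonconstant. Thus $f$ is a hump.

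Let $I=\{|t|<\min(\gamma,\theta)/2\}$, and normalize $f$ by $2\nu_I(\eta)=\frac12\int_If^2=1$. By Eq.~(\ref{Gamma}),
\[
\|f\|_\Cov^2=\int h_\gamma f^2=\gamma-\En(\nu_I).
\]
Lemma~\ref{data} and Proposition~\ref{lower} now give, for all large $A$,
\[
\mu_\infty\big(|\psi(0)|>(1-\varepsilon)A^2\big)\ge e^{-A^2[\|f\|_\Cov^2+\En(\nu_I)+2\varepsilon]}=e^{-A^2(\gamma+2\varepsilon)} .
\]
Letting $\varepsilon\to0$ completes the proof of Theorem~\ref{th2}.

The theorem also fixes the soliton content of an extreme event. For a large constant $C$, the event $\|q\|_{H^3}>C\sqrt a$ has probability at most $e^{-2\gamma a}$. Given $|\psi(0)|>a$, it therefore has probability tending to zero. Outside it, Eqs.~(\ref{cross}) and (\ref{tight}) hold with $A=\sqrt a$. Every eigenvalue then has $\Ima E=O(\sqrt a)$. For small $c$, those with $\Ima E<c\sqrt a$ contribute less than $a/2$ to $\sum_{E\in\Cp}\Ima E\ge a$. So the event involves at least $c'\sqrt a$ eigenvalues with imaginary part of order $\sqrt a$, for some $c'>0$, and none of larger order.

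\section{Conclusion}
For the periodic focusing NLSE with Gaussian forcing, we have shown that the distance-independent, heavy-tailed state observed in Ref.~\cite{Cazaubiel18} is reached at every nonlinearity-to-dispersion ratio. The mechanism is phase mixing on the invariant tori. The tail is exponential in the amplitude, with the rate given by Eqs.~(\ref{eig}) and (\ref{gamma}). This rate is the sum of two costs: the Gaussian cost of an initial group of amplitude of order $\sqrt a$, and the interaction energy needed to bring its solitons into phase at one point.

The results have a definite scope. The limit $z\to\infty$ is taken first and $a\to\infty$ second, at fixed period. We have not shown that these limits commute with $\theta\to\infty$, and we give neither the prefactor of the tail nor the relaxation distance. The mode amplitudes are Gaussian, whereas they are prescribed in Ref.~\cite{Cazaubiel18}. The two ensembles have the same local statistics for long periods, but the latter has bounded wave heights at fixed period. Finally, NLSE omits breaking and bound waves, which limit the range of $a$ that real water waves can reach.

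\end{document}
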